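\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\let\leq=\leqslant
\let\geq=\geqslant
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ol}{\mathcal{O}_l}
\newcommand{\Or}{\mathcal{O}_r}
\newcommand{\be}{\begin{enumerate}[{(}a{)}]}
\newcommand{\ee}{\end{enumerate}}
\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{defn}{Definition}

\begin{document}
\title{Finiteness of normalisation for non-commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
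Let $A$ be a filtered algebra over a field whose associated graded ring is connected, Noetherian and has enough normal elements. We prove that every prime factor ring of $A$ lies in an equivalent maximal order which is finitely generated over it on both sides. This extends Noether's theorem on the finiteness of integral closure, and it applies to the enveloping algebra of any finite dimensional Lie algebra. We also normalise non-commutative projective surfaces with a normal element. The proof rests on a non-commutative form of the Mori--Nagata theorem.
\end{abstract}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Normalisation and maximal orders}
Let $A$ be a prime Noetherian ring with Goldie quotient ring $Q$. A ring $B$ with $A \subseteq B \subseteq Q$ is \emph{equivalent} to $A$ if $aBb \subseteq A$ for some units $a,b \in Q$. An order that has no larger equivalent order is a \emph{maximal order} \cite[\S 5.1]{MR}. When $A$ is commutative, the equivalent overrings are the module-finite ones and the maximal orders are the normal domains. So Noether's theorem on integral closure says that a commutative affine domain is equivalent to a maximal order. This is what allows one to normalise a variety. We are concerned with the corresponding problem for the standard families of non-commutative algebras:
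\[\mbox{\emph{is every prime factor ring contained in an equivalent maximal order?}}\]

Noetherianity alone is not enough, by Akizuki's commutative example \cite{Ak}. The non-commutative setting adds two difficulties. First, Noether normalisation and the trace form, on which the usual proof depends, are not available. Second, an equivalent order may be finite on one side only. For example, the Weyl algebra $A_1$ in characteristic zero is not a finitely generated left module over the Noetherian subring $k + xA_1$.

\subsection{Known cases}
For affine algebras that are finite over their centres, the problem reduces to Noether's theorem by a trace argument; see \cite{Yu}. Joseph and Stafford \cite{JS} constructed equivalent maximal orders for primitive factors of semisimple enveloping algebras, using rings of $\mathfrak{k}$-finite vectors. Ardakov \cite[\S 3.11]{Ard} proved the ascending chain condition on equivalent orders for rings of Krull dimension one that are complete with respect to a normal element, by reducing modulo that element. Within Artin's programme for non-commutative surfaces \cite{Ar}, Rogalski, Sierra and Stafford \cite{RSS} and Hipwood \cite{Hi} constructed and classified the maximal orders attached to subalgebras of the three-dimensional Sklyanin algebra.

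We know of no earlier result that covers all prime factors of an enveloping algebra, or a general class of graded algebras of arbitrary dimension.

\subsection{The main result}
Fix a field $k$. A connected graded $k$-algebra has \emph{enough normal elements} if each of its graded prime factor rings other than $k$ contains a non-zero homogeneous normal element of positive degree.

\begin{MainThm}\label{MainA} Let $A$ be a prime factor ring of a $k$-algebra $U$. Suppose that $U$ has an exhaustive filtration $k = F_0U \subseteq F_1U \subseteq \cdots$ such that $\gr U$ is Noetherian and has enough normal elements. Let $\mathcal{E}$ be the set of orders that contain $A$ and are equivalent to $A$. Then
\be
\item every $B \in \mathcal{E}$ is finitely generated as a left and as a right $A$-module,
\item $\mathcal{E}$ satisfies the ascending chain condition, and
\item there is a non-zero ideal $\mathfrak{d}$ of $A$ with $\mathfrak{d}B + B\mathfrak{d} \subseteq A$ for all $B \in \mathcal{E}$.
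\ee
In particular, $A$ is contained in an equivalent maximal order.
\end{MainThm}

There is no restriction on $k$ or on the dimension, and the filtration need not make $\gr A$ prime or reduced. We may take $U$ to be the enveloping algebra of any finite dimensional Lie algebra; further examples are in \S\ref{Examples}. The proof is in \S\ref{PfA}.

\subsection{Graded algebras}\label{GrIntro}
Theorem \ref{MainA} follows from a graded statement which holds for a wider class of algebras. Let $R$ be a Noetherian connected graded algebra with a graded Auslander balanced dualising complex \cite{YZ}, and let $\delta$ be the associated canonical dimension. We recall what we need about these in \S\ref{Duality}.

\begin{defn} We call such an algebra $R$ \emph{admissible} if every graded prime factor ring $\overline{R}$ with $\delta(\overline{R}) \geq 3$ satisfies at least one of the following conditions:
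\begin{enumerate}[(i)]
\item there is a regular homogeneous $y \in \overline{R}$ of positive degree such that $\overline{R}y$ contains a non-zero two-sided ideal;
\item $\overline{R}$ has no graded prime factor ring of dimension $\delta(\overline{R}) - 1$.
\end{enumerate}
\end{defn}

Noetherian algebras with enough normal elements are admissible (Lemma \ref{Adm}). We will prove Theorem \ref{MainA} whenever $\gr U$ is admissible.

A \emph{finite prime $R$-algebra} is a prime $\mathbb{Z}$-graded algebra $S$ with a graded homomorphism $R \to S$ that makes $S$ finitely generated on both sides. An \emph{overring} of $S$ is a graded ring between $S$ and its graded quotient ring. An overring is \emph{finite} if it is finitely generated over $R$ on both sides, and \emph{integral} if each of its finite subsets lies in a finite overring.

\begin{MainThm}\label{MainB} Let $R$ be admissible and let $S$ be a finite prime $R$-algebra. Then every integral overring of $S$ is finite.
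\end{MainThm}

The proof is in \S\ref{PfB}. We do not know whether conditions (i) and (ii) can be dropped.

\subsection{The strategy of the proof}
The integral elements do not form a ring, so we use Zorn's Lemma to choose a \emph{maximal} integral overring $\Lambda$. We have to show that $\Lambda$ is finite, and we cannot assume that it is Noetherian. We argue by induction on $d = \delta(S)$. The inductive hypothesis gives the finiteness of $\Lambda/P$ for the reflexive primes $P$, and from this we deduce the finiteness of $\Lambda/I$ for every reflexive ideal $I$. The element $y$ in (i) then lets us return to $\Lambda$, by Nakayama's Lemma. This outline is that of Marot's lifting theorem for commutative Nagata rings \cite{Mar}, \cite[\S 41]{Mat}.

The algebra $S$ need not inherit an element like $y$ from $R$, and $y$ need not normalise $\Lambda$. We therefore let $y$ act on a suitable left ideal of $\Lambda$; see \S\ref{LeftIdeal}.

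\subsection{A Mori--Nagata theorem}
The classical Mori--Nagata theorem says that the integral closure of a Noetherian domain is a Krull domain. Our induction needs the following substitute, which does not require admissibility. We write $\Ol(I) = \{q : qI \subseteq I\}$ and $\Or(I) = \{q : Iq \subseteq I\}$.

\begin{MainThm}\label{MainC} Let $R$ be a Noetherian connected graded algebra with a graded Auslander balanced dualising complex. Let $\Lambda$ be a maximal integral overring of a finite prime $R$-algebra of dimension $d \geq 1$. Then
\be
\item $\Ol(I) = \Or(I) = \Lambda$ for every non-zero graded ideal $I$ of $\Lambda$,
\item the graded reflexive ideals of $\Lambda$ satisfy the ascending chain condition, and
\item if $P$ is a graded reflexive prime ideal, then $\Lambda/P$ is an integral overring of a finite prime $R$-algebra of dimension $d-1$.
\ee
\end{MainThm}

This is proved in \S\ref{Integral}.

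\subsection{Non-commutative surfaces}
Since admissibility imposes no condition in dimension at most two, we can normalise a surface that contains a curve cut out by a normal element, without knowing its birational type.

\begin{MainThm}\label{MainD} Let $R$ be a prime Noetherian connected graded algebra with a homogeneous normal element $x$ of positive degree. Suppose that $R/xR$ has a graded Auslander balanced dualising complex and that $\delta(R/xR) \leq 2$. Then $R$ has a finite overring $\Lambda$ which is a graded maximal order: $\Ol(I) = \Or(I) = \Lambda$ for every non-zero graded ideal $I$ of $\Lambda$.
\end{MainThm}

The proof is in \S\ref{PfD}.

\section{Preliminaries}

\subsection{Conventions}
Until the end of \S\ref{Finiteness}, all modules, ideals and subrings are $\mathbb{Z}$-graded, all elements are homogeneous, and maps are homogeneous of arbitrary degree. We fix a Noetherian connected graded algebra $R$ with a graded Auslander balanced dualising complex $\mathbf{D}$, and we put $\m = R_{\geq 1}$. Modules and bimodules are over $R$ unless we say otherwise, and $k$ acts centrally on bimodules.

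A bimodule is \emph{finite} if it is finitely generated on both sides, and \emph{ind-finite} if it is a directed union of finite sub-bimodules. Both classes are closed under subquotients and under tensor products over $R$. We use the left-right mirror image of a statement without comment.

\subsection{Duality}\label{Duality}
For a finitely generated module $M$, put
\[\delta(M) = \sup\{i : \Ext^{-i}_R(M,\mathbf{D}) \neq 0\}.\]
A module is \emph{$n$-pure} if all its non-zero finitely generated submodules have dimension $n$. We write $H^i_\m$ for local cohomology and $(-)^\vee$ for the graded $k$-linear dual. We use the following results of Van den Bergh \cite{VdB} and of Yekutieli and Zhang \cite{YZ}.

\begin{enumerate}[(D1)]
\item The functor $\RHom_R(-,\mathbf{D})$ is a duality between the bounded derived categories of finitely generated left and right modules, and $\Ext^{-i}_R(M,\mathbf{D}) \cong H^i_\m(M)^\vee$ \cite[Theorem 5.1]{VdB}. So $H^i_\m(M)$ has finite dimensional components and vanishes in large degrees. Also $\delta(M) \geq 0$ when $M \neq 0$, with equality exactly when $M$ is finite dimensional.
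\item The dimension $\delta$ is exact and finitely partitive \cite[Theorem 2.10 and \S 4]{YZ}. Thus a module of dimension at most $n$ has finite length modulo the modules of dimension less than $n$. This length is additive and invariant under shifts. In particular, $\delta(M/\varphi M) < \delta(M)$ for every injective endomorphism $\varphi$ of $M \neq 0$.
\item Every factor ring of $R$ has a graded Auslander balanced dualising complex, which defines the same $\delta$ \cite[\S 4]{YZ}.
\item Let $d = \delta(R)$ and let $\omega = H^{-d}(\mathbf{D})$, a finite bimodule. Then $\Ext^{-d}_R(M,\mathbf{D}) = \Hom_R(M,\omega)$. If $M$ is $d$-pure, the evaluation map
\[M \to \Hom_{R^\op}(\Hom_R(M,\omega),\omega)\]
is injective \cite[\S 2]{YZ}.
\item The left and right local cohomology of a finite bimodule $M$ agree as bimodules \cite[Corollary 4.8]{VdB}. Hence $M$ has the same dimension on both sides, and
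\[\Hom_R(M,\omega) \cong \Hom_{R^\op}(M,\omega)\]
as bimodules. In particular, this bimodule is finite.
\end{enumerate}

\subsection{Changing sides}\label{Sides}
The next observation rules out the behaviour of $k + xA_1$.

\begin{lem} Let $M$ and $N$ be finite bimodules, and suppose that $N$ is $\delta(R)$-pure as a right module. Then $\Hom_{R^\op}(M,N)$ is a finite bimodule.
\end{lem}
\begin{proof} By (D5), the bimodule $N' = \Hom_{R^\op}(N,\omega)$ is finite. By (D4) and (D5), there is an embedding of bimodules
\[N \hookrightarrow \Hom_R(N',\omega) \cong \Hom_{R^\op}(N',\omega).\]
By adjunction, $\Hom_{R^\op}(M,N)$ embeds in $\Hom_{R^\op}(M \otimes_R N',\omega)$. This is finite by (D5).
\end{proof}

\subsection{Admissible algebras}\label{Adm}
\begin{lem} Let $T$ be a Noetherian connected graded algebra.
\be
\item If $T$ is admissible, then so is every factor ring of $T$.
\item If $x \in T$ is normal of positive degree and $T/xT$ is admissible, then so is $T$.
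\item If $T$ has enough normal elements, then $T$ is admissible.
\ee
\end{lem}
\begin{proof} Part (a) follows from (D3). The required dualising complex exists by \cite[Theorem 5.1]{YZ} in case (b), and by \cite[\S 5]{YZ} in case (c). A non-zero normal element of a prime ring is regular, so if it has positive degree it satisfies condition (i) of Definition \ref{GrIntro}. This proves (c). It also proves (b), because a prime factor ring of $T$ in which $x$ vanishes is a factor ring of $T/xT$.
\end{proof}

\subsection{Finite prime algebras}\label{FPA}
We now fix a finite prime $R$-algebra $S$ and put $d = \delta(S)$. Using (D3), we replace $R$ by its image in $S$, so that $\delta(R) = d$.

By the graded Goldie theorem \cite[Theorems 1 and 4]{GS}, every essential one-sided ideal of $S$ contains a regular element. The ring $Q$ obtained by inverting the regular elements is graded simple and graded Artinian.

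\begin{lem}
\be
\item $Q$ is $d$-pure, and every finitely generated submodule of $Q/S$ has dimension less than $d$.
\item A left ideal $K$ of $S$ with $\delta(S/K) < d$ contains a regular element of $S$. So does every non-zero $S$-sub-bimodule of $Q$.
\item A one-sided ideal of $Q$ which is an $S$-bimodule is either $0$ or $Q$.
\item If $M, N \subseteq Q$ are finite bimodules and $M$ contains a unit of $Q$, then $\{q \in Q : qM \subseteq N\}$ is a finite bimodule.
\ee
\end{lem}
\begin{proof} (a) Let $T$ be the largest left submodule of $S$ of dimension less than $d$. It is a right ideal of $S$, so it is a finite bimodule, and by (D5) it has dimension less than $d$ on the right. Write $S = \sum s_iR$. Then the ideal $ST = \sum s_iT$ also has dimension less than $d$ on the right. A non-zero ideal contains a right ideal $cS \cong S$ with $c$ regular, so $T = 0$. Finally, $Q$ is the directed union of the left modules $Sc^{-1} \cong S$, and $Sc^{-1}/S \cong S/Sc$ has dimension less than $d$ by (D2).

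(b) By (a), $K$ is essential. A non-zero $S$-sub-bimodule of $Q$ meets $S$ in a non-zero ideal, which is also essential.

(c) Let $V$ be a right ideal of $Q$ with $SV \subseteq V$, and let $c \in S$ be regular. Then $cV \subseteq V$ have the same length, so $c^{-1}V = V$. Hence $V$ is a two-sided ideal of $Q$.

(d) This bimodule embeds in $\Hom_{R^\op}(M,N)$. Apply Lemma \ref{Sides}.
\end{proof}

An integral overring $\Lambda$ is the directed union of the finite overrings that it contains. So it is finite as soon as it is finitely generated on one side. By Zorn's Lemma, every integral overring lies in a maximal one.

\section{Integral overrings}\label{Integral}

Throughout this section $d \geq 1$, and $\Lambda$ is a maximal integral overring of $S$.

\subsection{Length in codimension one}\label{Length}
Call a module \emph{small} if all its finitely generated submodules have dimension at most $d-1$, and \emph{negligible} if they all have dimension at most $d-2$. By (D5), an ind-finite bimodule is negligible on the left if and only if it is negligible on the right.

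For a finitely generated small module $M$, let $\ell(M)$ be its length modulo negligible modules. For an arbitrary small module, let $\ell(M)$ be the supremum of $\ell$ over its finitely generated submodules. Then $\ell$ is additive on short exact sequences. If $\ell(M)$ is finite, then $M$ has a finitely generated submodule with negligible quotient.

The following is a version of the Krull--Akizuki argument.

\begin{lem} Let $M \subseteq Q$ be a directed union of finitely generated left submodules $M_i$ such that $M_j/M_i$ is small whenever $M_i \subseteq M_j$. Let $\varphi$ be an injective endomorphism of $M$ that preserves each $M_i$. Then $M/\varphi M$ is small and $\ell(M/\varphi M) < \infty$.
\end{lem}
\begin{proof} Each $M_i/\varphi M_i$ is small by (D2). For $M_i \subseteq M_j$, computing $\ell(M_j/\varphi M_i)$ in two ways gives
\[\ell(M_j/M_i) + \ell(M_i/\varphi M_i) = \ell(M_j/\varphi M_j) + \ell(\varphi M_j/\varphi M_i).\]
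Since $\varphi M_j/\varphi M_i \cong M_j/M_i$, the number $\ell(M_i/\varphi M_i)$ does not depend on $i$. Every finitely generated submodule of $M/\varphi M$ is a subquotient of some $M_i/\varphi M_i$.
\end{proof}

\begin{cor} Let $c \in S$ be regular. Then $\ell$ is finite on the left module $\Lambda/\Lambda c$ and on the right module $\Lambda/c\Lambda$. It is finite on both sides on $\Lambda/I$, for every non-zero ideal $I$ of $\Lambda$.
\end{cor}
\begin{proof} Apply the Lemma to the finite overrings in $\Lambda$, and use Lemma \ref{FPA}(b).
\end{proof}

\subsection{Closures}\label{Closure}
The \emph{left closure} of a left submodule $M \subseteq Q$ is the largest left submodule $M'$ of $Q$ containing $M$ such that $M'/M$ is negligible. Taking left closures is idempotent and commutes with directed unions. For $q \in Q$, the module $M'q$ lies in the left closure of $Mq$. Right closures are defined symmetrically.

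\begin{lem} Let $M, N \subseteq Q$ be ind-finite $S$-bimodules.
\be
\item The left and right closures of $M$ coincide. This common closure $\widehat{M}$ is an ind-finite $S$-bimodule, and it is finite if $M$ is finite.
\item $\widehat{M}\,\widehat{N} \subseteq \widehat{MN}$.
\ee
\end{lem}
\begin{proof} (a) Passing to directed unions, we may assume that $M$ is finite and non-zero. Let $M'$ be its left closure.

We first show that $M'$ is finitely generated on the left. This is Gabber's maximality principle; compare \cite[\S 2]{YZ}. Let $M_1$ be a finitely generated left module between $M$ and $M'$. Since $\delta(M_1/M) \leq d-2$, restriction $\Hom_R(M_1,\omega) \to \Hom_R(M,\omega)$ is an isomorphism. By (D4), $M_1$ embeds in the Noetherian module $\Hom_{R^\op}(\Hom_R(M,\omega),\omega)$. These embeddings are compatible with inclusions, so the modules $M_1$ satisfy the ascending chain condition.

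It follows, using Lemma \ref{FPA}(b), that $M'c \subseteq M$ for some regular $c \in S$. As $M'S \subseteq M'$, the set $I = \{s \in S : M's \subseteq M\}$ is an ideal of $S$ containing $c$. Now $M' \subseteq \{q : qI \subseteq M\}$, so $M'$ is a finite bimodule by Lemma \ref{FPA}(d). Hence $M'/M$ is also negligible on the right, and $M'$ lies in the right closure of $M$. By symmetry the two closures are equal, and so they are stable under $S$ on both sides.

(b) Left closures give $\widehat{M}\,\widehat{N} \subseteq \widehat{M\widehat{N}}$, and right closures give $M\widehat{N} \subseteq \widehat{MN}$.
\end{proof}

We say that $M$ is \emph{closed} if $\widehat{M} = M$. By the Lemma, the closure of a finite overring is a finite overring. So $\widehat{\Lambda}$ is an integral overring, and by maximality \emph{$\Lambda$ is closed}. The closure of an ideal of $\Lambda$ is again an ideal of $\Lambda$.

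\subsection{A lower bound for degrees}\label{Degrees}
\begin{lem} There is an integer $b \geq 0$ such that $\Lambda_n = 0$ for all $n < -b$.
\end{lem}
\begin{proof} Let $X$ be a finite set of algebra generators of $S$, containing $1$, whose elements have degree at most $w$. Let $r$ be the length of $Q$ as a graded right $Q$-module. For a non-zero right ideal $V$ of $Q$, the chain of right ideals $V \subseteq XV \subseteq X^2V \subseteq \cdots$ becomes stationary within $r$ steps. Its union is an $S$-bimodule, so $X^rV = Q$ by Lemma \ref{FPA}(c).

Suppose that $0 \neq a \in \Lambda$ has degree less than $-rw$. Then $aX^rV = aQ \neq 0$ for every such $V$, so $(aX^r)^j \neq 0$ for all $j \geq 1$. These sets lie in a single finite overring, and the elements of $(aX^r)^j$ have degree at most $-j$. This is impossible, since a finitely generated module is bounded below. So we may take $b = rw$.
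\end{proof}

\subsection{Left and right orders of ideals}\label{Orders}
\begin{prop} $\Ol(I) = \Or(I) = \Lambda$ for every non-zero ideal $I$ of $\Lambda$.
\end{prop}
\begin{proof} By symmetry we need only consider $\Ol(I)$. Since $\Ol(I) \subseteq \Ol(\widehat{I})$, we may assume that $I$ is closed. The ring $\Ol(I)$ contains $\Lambda$, so it is enough to show that it is integral.

Choose a regular element $c \in I \cap S$. The right module $I/c\Lambda$ has finite $\ell$ by Corollary \ref{Length}. So there is a finite overring $B_0 \subseteq \Lambda$ such that $V := I \cap B_0$ contains $c$ and $I/V\Lambda$ is negligible on the right. Hence
\[I = \widehat{V\Lambda} = \bigcup_B \widehat{VB},\]
where $B$ runs over the finite overrings contained in $\Lambda$.

Let $q_1,\ldots,q_m \in \Ol(I)$. The $q_iV$ are finitely generated right submodules of $I$, so they all lie in $W := \widehat{VB}$ for some $B$. By Lemma \ref{Closure}, $W$ is a finite $S$-bimodule and $WB \subseteq W$. Thus $q_iVB \subseteq W$, and taking right closures gives $q_iW \subseteq W$. So all the $q_i$ lie in $\Ol(W)$, which is a finite overring by Lemma \ref{FPA}(d).
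\end{proof}

\subsection{Reflexive ideals}\label{Reflexive}
We can now use the standard calculus of divisorial ideals, as in \cite{Ch} and \cite[\S 5.1]{MR}. Since $\Lambda$ is not yet known to be Noetherian, we give the details.

A \emph{fractional ideal} is a non-zero $\Lambda$-sub-bimodule $F$ of $Q$ such that $cF + Fc \subseteq \Lambda$ for some regular $c \in S$. Then $\Ol(F)$ preserves the non-zero ideal $Fc\Lambda$. So $\Ol(F) = \Lambda$ by Proposition \ref{Orders}, and similarly $\Or(F) = \Lambda$. Therefore
\[F^* := \{q : Fq \subseteq \Lambda\} = \{q : FqF \subseteq F\} = \{q : qF \subseteq \Lambda\}.\]
This is again a fractional ideal, by Lemma \ref{FPA}(b). We have $F \subseteq F^{**}$ and $F^{***} = F^*$.

A non-zero ideal $I$ of $\Lambda$ is \emph{reflexive} if $I = I^{**}$, or equivalently if $I = F^*$ for some fractional ideal $F \supseteq \Lambda$. Reflexive ideals are closed: for $x \in F$, the module $\widehat{I}x$ lies in the left closure of $Ix$, and hence in $\Lambda$.

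\subsection{Closed prime ideals}\label{Primes}
\begin{prop} Let $P$ be a non-zero closed prime ideal of $\Lambda$. Then $\Lambda/P$ is an integral overring of a finite prime $R$-algebra of dimension $d-1$.
\end{prop}
\begin{proof} Write $\overline{\Lambda} = \Lambda/P$. By Corollary \ref{Length} it is small with finite $\ell$. Since $P$ is closed, it is $(d-1)$-pure on both sides. Choose a finite overring $B \subseteq \Lambda$ whose image $\overline{B}$ is such that $\overline{\Lambda}/\overline{B}$ is negligible. Then $\delta(\overline{B}) = d-1$, and $\Lambda$ is the closure of $B + P$.

Let $J$ and $J'$ be ideals of $B$ with $JJ' \subseteq P$. By Lemma \ref{Closure}(b), $J\Lambda J'$ lies in the closure of $J(B+P)J'$, and hence in $P$. So one of $J$, $J'$ lies in $P$. Thus $\overline{B}$ is a finite prime $R$-algebra.

Let $\mathcal{C}$ be the set of regular elements of $\overline{B}$. Suppose that $a \in \overline{\Lambda}$, $c \in \mathcal{C}$ and $ac = 0$. Then $a\overline{B}$ is a quotient of $\overline{B}/c\overline{B}$, so it has dimension less than $d-1$, and $a = 0$ by purity. By symmetry, the elements of $\mathcal{C}$ are regular in $\overline{\Lambda}$.

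For any $a \in \overline{\Lambda}$, let $K = \{x \in \overline{B} : ax \in \overline{B}\}$. Then $\overline{B}/K$ embeds in $\overline{\Lambda}/\overline{B}$, so $K$ meets $\mathcal{C}$ by Lemma \ref{FPA}(b) applied to $\overline{B}$. It follows that $\mathcal{C}$ is a right Ore set in $\overline{\Lambda}$ and that
\[\overline{\Lambda} \subseteq \overline{\Lambda}\mathcal{C}^{-1} = \overline{B}\mathcal{C}^{-1}.\]
So $\overline{\Lambda}$ is an overring of $\overline{B}$. It is integral because $\Lambda$ is.
\end{proof}

\subsection{Proof of Theorem \ref{MainC}}\label{PfC}
Part (a) is Proposition \ref{Orders}, and part (c) follows from Proposition \ref{Primes}. If $I \subsetneq J$ are reflexive ideals, then $J/I$ is not negligible because $I$ is closed. Hence
\begin{equation}\label{Drop} \ell(\Lambda/J) < \ell(\Lambda/I) < \infty, \end{equation}
which proves (b). \qed

\section{The finiteness theorem}\label{Finiteness}

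We keep the notation of \S\ref{Integral}.

\subsection{Small dimension}\label{SmallDim}
\begin{prop} If $d \leq 2$, then every integral overring of $S$ is finite.
\end{prop}
\begin{proof} If $d = 0$, then $S$ is finite dimensional and $Q = S$. So let $d \geq 1$; it is enough to consider $\Lambda$. Let $b$ be as in Lemma \ref{Degrees}.

The ideal of $S$ generated by $S_{>2b}$ is non-zero and lies in positive degrees, so $S$ has a regular element of positive degree. Thus $Q$ is the directed union of modules $Sc^{-1}$ with $\deg c$ arbitrarily large. For fixed $i$ and $n$, we have $H^i_\m(Sc^{-1})_n \cong H^i_\m(S)_{n + \deg c}$, and this vanishes when $\deg c$ is large. Hence $H^i_\m(Q) = 0$, and
\[H^i_\m(Q/S) \cong H^{i+1}_\m(S) \quad\mbox{for all } i \geq 0.\]

If $d = 1$, then $\Lambda/S \subseteq H^0_\m(Q/S) \cong H^1_\m(S)$. As $\Lambda/S$ is bounded below, it is finite dimensional by (D1).

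Now let $d = 2$, and let $B \subseteq \Lambda$ be a closed finite overring. Then $H^0_\m(Q/B) = 0$, so $H^1_\m(B/S)$ embeds in $H^1_\m(Q/S) \cong H^2_\m(S)$. Suppose that $R$ is generated in degrees at most $w$, and fix a set $W$ of $w$ consecutive integers less than $-b$. For a subquotient $M$ of the left module $B/S$, put
\[h(M) = \sum_{n \in W} \dim_k H^1_\m(M)_n.\]
This function is additive, because $H^2_\m(M) = 0$ and $H^0_\m(M)$ vanishes in the degrees in $W$.

We claim that $h(M) \geq 1$ when $\delta(M) = 1$. We may assume that $H^0_\m(M) = 0$. Then $\widetilde{M} = \varinjlim \Hom_R(\m^j,M)$ has no $\m$-torsion, and $\widetilde{M}/M \cong H^1_\m(M)$. This quotient is infinite dimensional, since otherwise the duality in (D1) would make $M$ finite dimensional. So $\widetilde{M}$ is non-zero in arbitrarily small degrees. If $h(M) = 0$, then $\widetilde{M}$ vanishes in the degrees in $W$, and its components of smaller degree form a non-zero submodule. This submodule is bounded above and hence $\m$-torsion, a contradiction.

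Therefore $\ell(B/S) \leq h(B/S) \leq \sum_{n \in W}\dim_k H^2_\m(S)_n$. This bound does not depend on $B$, so $\ell(\Lambda/S)$ is finite. Hence $\Lambda$ is the closure of a finite overring, and it is finite by Lemma \ref{Closure}.
\end{proof}

\subsection{Factor rings by reflexive ideals}\label{Factors}
From now until \S\ref{PfB} we assume that $d \geq 3$, and we make the following inductive hypothesis:
\begin{center}
\emph{integral overrings of finite prime $R$-algebras of dimension $d-1$ are finite.}
\end{center}

\begin{lem} Let $I$ and $J$ be reflexive ideals of $\Lambda$.
\be
\item The left module $J^*/\Lambda$ embeds in a finite direct sum of shifts of $\Lambda/J$.
\item If $J' \supseteq I$ is an ideal with $JJ' \subseteq I$, then the left module $J'/I$ embeds in a finite direct sum of shifts of $J^*/\Lambda$.
\ee
\end{lem}
\begin{proof} (a) By Corollary \ref{Length}, there are $v_1,\ldots,v_m \in J$ such that $J/\sum v_j\Lambda$ is negligible on the right. Send $u \in J^*$ to $(uv_j + J)_j$. The kernel of this map contains $\Lambda$. If $u$ is in the kernel, then $uJ \subseteq J$ because $J$ is closed, so $u \in \Lambda$ by Proposition \ref{Orders}.

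(b) Let $c \in I \cap S$ be regular, so that $\Lambda \subseteq I^* \subseteq c^{-1}\Lambda$. By Corollary \ref{Length}, there are $q_1,\ldots,q_m \in I^*$ such that $I^*/\sum q_j\Lambda$ is negligible on the right. For $a \in J'$ we have $Jaq_j \subseteq \Lambda$, so $aq_j \in J^*$. Send $a$ to $(aq_j + \Lambda)_j$. Since $\Lambda$ is closed, the kernel consists of those $a$ with $aI^* \subseteq \Lambda$. So the kernel is $I^{**} = I$.
\end{proof}

\begin{prop} For every non-zero ideal $I$ of $\Lambda$, the left $R$-modules $\Lambda/I^{**}$ and $I^*/\Lambda$ are finitely generated.
\end{prop}
\begin{proof} Since $I^* = I^{***}$, we may assume that $I$ is reflexive and proper. By part (a) of the Lemma it is enough to consider $\Lambda/I$. We use induction on $\ell(\Lambda/I)$. If $I$ is prime, the result follows from Proposition \ref{Primes} and the inductive hypothesis on $d$.

Otherwise there are ideals $J_0$ and $J_0'$, both strictly containing $I$, with $J_0J_0' \subseteq I$. Put
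\begin{align*}
J' &= \{a \in \Lambda : J_0a \subseteq I\} = (\Lambda + I^*J_0)^*,\\
J &= \{a \in \Lambda : aJ' \subseteq I\} = (\Lambda + J'I^*)^*.
\end{align*}
These are reflexive ideals containing $J_0'$ and $J_0$ respectively, and $JJ' \subseteq I$. By \eqref{Drop} and induction, $\Lambda/J$ and $\Lambda/J'$ are finitely generated. By the Lemma, so are $J^*/\Lambda$ and $J'/I$. Hence $\Lambda/I$ is finitely generated.
\end{proof}

\subsection{A left ideal of $\Lambda$}\label{LeftIdeal}
Some product of prime ideals of $R$ is zero. So we can fix a prime $\p$ of $R$ whose left annihilator in $S$ is non-zero. Define
\[\overline{R} = R/\p, \qquad E = \{q \in Q : q\p = 0\}, \qquad L = \Lambda \cap E, \qquad N = S \cap E \neq 0.\]
Then $E$, $L$ and $N$ are left ideals of $Q$, $\Lambda$ and $S$ respectively, and all three are right $\overline{R}$-modules. Since $Q$ is $d$-pure, $\delta(\overline{R}) = d$. The bimodule $L$ is the directed union of the finite bimodules $B \cap E$, where $B \subseteq \Lambda$ is a finite overring, and $L/N$ is small.

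\begin{lem}
\be
\item Every regular element $c \in \overline{R}$ acts bijectively on $E$, and the inverse is right multiplication by an element of $Q$.
\item If $L$ is finitely generated as a left $R$-module, then $\Lambda$ is finite.
\ee
\end{lem}
\begin{proof} (a) If $q \in E$ and $qc = 0$, then $q\overline{R}$ is a quotient of $\overline{R}/c\overline{R}$, so $q = 0$ by purity. Thus $c$ acts on the left $Q$-module $E$ by an injective endomorphism, which is bijective as $E$ has finite length. Since $E$ is a direct summand of $Q$, each of its endomorphisms is right multiplication by an element of $Q$.

(b) The left annihilator of $N$ in $Q$ is a left ideal and an $S$-bimodule, so it is zero by Lemma \ref{FPA}(c). As $Q$ is graded Artinian, there are $n_1,\ldots,n_m \in N$ whose common left annihilator is zero. The map $a \mapsto (an_j)_j$ embeds $\Lambda$ in a finite direct sum of shifts of $L$.
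\end{proof}

\subsection{Using the element $y$}\label{UseY}
\begin{prop} Suppose that $y \in \overline{R}$ is regular of positive degree and that $\overline{R}y$ contains a non-zero ideal $\fa$ of $\overline{R}$. Then $L$ is a finitely generated left $R$-module.
\end{prop}
\begin{proof} The largest ideal contained in $\overline{R}y$ is graded, so we may take $\fa$ to be graded. Let $c \in \fa$ be regular. By Lemmas \ref{Length} and \ref{LeftIdeal}(a), the left module $L/Lc$ is small with finite $\ell$. The same is then true of its quotient $L/L\fa$. So there is a finite overring $B \subseteq \Lambda$ such that, with $N' = B \cap E$, the bimodule
\[Y := L/(N' + L\fa)\]
is negligible on the left. It is ind-finite, so it is negligible on the right as well.

Write $N' = \sum n_jR$. The left ideal $K = \{s \in S : sn_j \in L\fa \mbox{ for all } j\}$ satisfies $\delta(S/K) < d$, because $L/L\fa$ is small. By Lemma \ref{FPA}(b) it contains a regular element $s$. Then $s(N' + L\fa) \subseteq L\fa$.

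Consider the ind-finite bimodule $X = SsL + L\fa \subseteq L$. As a right module, $X/L\fa$ is a sum of quotients of shifts of $Y$. So it is negligible on the right, and hence on the left.

Let $u \in Q$ induce the inverse of $y$ on $E$, as in Lemma \ref{LeftIdeal}(a). Then $L\fa u \subseteq Lyu = L \subseteq \Lambda$, and $Xu$ lies in the left closure of $L\fa u$. Since $\Lambda$ is closed, $Xu \subseteq \Lambda$. For the non-zero ideal $I = \Lambda s\Lambda$ we obtain
\[ILu = \Lambda sLu \subseteq \Lambda, \quad\mbox{that is,}\quad Lu \subseteq I^*.\]

The left module map $L \to I^*/\Lambda$ given by $a \mapsto au + \Lambda$ has kernel $Ly$. Indeed, if $au \in \Lambda$, then $au \in \Lambda \cap E = L$ and $a = (au)y$; the converse is clear. By Proposition \ref{Factors}, $L/Ly$ is therefore finitely generated.

So $L = M + Ly$ for some finite sub-bimodule $M$ of $L$. Since $My \subseteq M$, we have $L = M + Ly^n$ for all $n$. Now $L$ is bounded below by Lemma \ref{Degrees}, and $\deg y > 0$. Hence $L = M$.
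\end{proof}

\subsection{Proof of Theorem \ref{MainB}}\label{PfB}
By Lemma \ref{Adm}(a), replacing $R$ by its image in $S$ preserves admissibility. We use induction on $d$. By Proposition \ref{SmallDim} we may assume that $d \geq 3$ and that the hypothesis of \S\ref{Factors} holds. It is enough to show that the maximal integral overring $\Lambda$ is finite. By Lemma \ref{LeftIdeal}(b), it is enough to show that $L$ is finitely generated.

The prime factor ring $\overline{R}$ has dimension $d \geq 3$, so it satisfies condition (i) or (ii) of Definition \ref{GrIntro}. In case (i), apply Proposition \ref{UseY}.

In case (ii), let $M$ be a finite sub-bimodule of $L/N$ and let $\mathfrak{b} \supseteq \p$ be its right annihilator in $R$. Since $M$ is finitely generated on the left, the right module $R/\mathfrak{b}$ embeds in a finite direct sum of shifts of $M$. So $\delta(R/\mathfrak{b}) = \delta(M) \leq d-1$. If equality held, then by exactness some prime $\mathfrak{q} \supseteq \mathfrak{b}$ would satisfy $\delta(R/\mathfrak{q}) = d-1$, contrary to (ii). Hence $L/N$ is negligible. So $L \subseteq \widehat{S}$, which is finite by Lemma \ref{Closure}. \qed

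\section{Applications}

We now drop the convention that all objects are graded.

\subsection{The Rees ring}\label{Rees}
Let $U$ be a filtered algebra with $F_0U = k$ and $\gr U$ admissible. By Lemma \ref{Adm}(c), this includes the algebras in Theorem \ref{MainA}. Let $A$ be a prime factor ring of $U$, with the quotient filtration and with Goldie quotient ring $Q(A)$. The Rees ring
\[R = \bigoplus_{n \geq 0} (F_nA)t^n \subseteq A[t]\]
is prime, Noetherian and connected graded, and its graded quotient ring is $Q(A)[t,t^{-1}]$. The element $t$ is central and $R/tR = \gr A$ is a graded factor ring of $\gr U$. So $R$ is admissible by Lemma \ref{Adm}(a) and (b).

For a graded overring $\mathcal{B}$ of $R$, let $\mathcal{B}^\circ \subseteq Q(A)$ be its image under $t \mapsto 1$. If $\mathcal{B}$ is finite, then $\mathcal{B}^\circ$ is finitely generated over $A$ on both sides.

\begin{lem} Let $\mathcal{B}$ be a finite graded overring of $R$, and let $C \supseteq B := \mathcal{B}^\circ$ be an order equivalent to $B$. Then $C = \mathcal{C}^\circ$ for some finite graded overring $\mathcal{C} \supseteq \mathcal{B}$.
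\end{lem}
\begin{proof} Clearing denominators, we have $aCb \subseteq B$ for some regular $a, b \in B$. The ring $C' = B + BaC$ satisfies $C'b \subseteq B$ and $aC \subseteq C'$. So we may proceed in two steps, and by symmetry we may assume that $Cb \subseteq B$.

Then $I = \{x \in B : Cx \subseteq B\}$ is a non-zero ideal of $B$ with $CI \subseteq I$. Put $\mathcal{I} = \mathcal{B} \cap I[t,t^{-1}]$. By Lemma \ref{FPA}(b) and (d), $\Ol(\mathcal{I})$ is a finite graded overring, and it contains $\mathcal{B}$. Let $q \in C$. Each element of $q\mathcal{I}$ is multiplied into $\mathcal{I}$ by a power of $t$, and $\mathcal{I}$ is finitely generated on the right. So $qt^n \in \Ol(\mathcal{I})$ for large $n$. Hence $\mathcal{C} = \Ol(\mathcal{I}) \cap C[t,t^{-1}]$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{MainA}}\label{PfA}
(a) Apply Lemma \ref{Rees} with $\mathcal{B} = R$.

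(b) By repeated use of Lemma \ref{Rees}, an ascending chain in $\mathcal{E}$ lifts to an ascending chain of finite graded overrings of $R$. The union of this chain is integral, so it is finite by Theorem \ref{MainB}. Hence both chains terminate. Equivalence of orders is transitive, so any maximal element $\Gamma$ of $\mathcal{E}$ is a maximal order.

(c) By (a), there are regular elements $c, c' \in A$ with $\Gamma c \subseteq A$ and $c'\Gamma \subseteq A$. So $\fc = \Gamma cc'\Gamma$ is a non-zero ideal of $\Gamma$ contained in $A$. We have $\Ol(\fc) = \Or(\fc) = \Gamma$ by \cite[Proposition 5.1.4]{MR}.

Let $B \in \mathcal{E}$. Then $\fc B\fc$ is a $\Gamma$-bimodule which is contained in $B$ and closed under multiplication. So $\Gamma + \fc B\fc$ is a ring. It is a finitely generated $A$-module by (a), so it lies in $\mathcal{E}$, and therefore $\fc B\fc \subseteq \Gamma$. Now $\fc(B\fc^2) \subseteq \fc$ gives $B\fc^2 \subseteq \Or(\fc) = \Gamma$, and so $B\fc^3 \subseteq \fc \subseteq A$. Similarly $\fc^3B \subseteq A$. Thus we may take $\mathfrak{d} = \fc^3$, which is non-zero because $\Gamma$ is prime. \qed

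\subsection{Enveloping algebras and quantum algebras}\label{Examples}
\begin{cor} The conclusions of Theorem \ref{MainA} hold for every prime factor ring of each of the following algebras:
\be
\item the enveloping algebra of a finite dimensional Lie algebra over $k$;
\item an algebra generated by elements $x_1,\ldots,x_n$ of positive integer weights, in which, for all $i<j$ and some $q_{ij} \in k^\times$, the element $x_jx_i - q_{ij}x_ix_j$ is a linear combination of monomials of smaller weight than $x_ix_j$;
\item the quantised coordinate rings $\mathcal{O}_q(M_n)$ and $\mathcal{O}_q(SL_n)$, for any $q \in k^\times$;
\item an admissible connected graded algebra.
\ee
\end{cor}
\begin{proof} In (b), filter by weight. The associated graded ring is a factor of a quantum affine space, so it is Noetherian and has enough normal elements. Part (a) is a special case of (b). So is (c): give the generator $x_{ij}$ the weight $ij$, and note that $ij + lm > im + lj$ when $i < l$ and $j < m$. In (d), filter by degree and use \S\ref{Rees} and \S\ref{PfA}.
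\end{proof}

\subsection{Proof of Theorem \ref{MainD}}\label{PfD}
The algebra $R/xR$ is admissible, because it has no prime factor ring of dimension at least three. So $R$ is admissible by Lemma \ref{Adm}(b). If $\delta(R) = 0$, then $R = k$ and there is nothing to prove. Otherwise let $\Lambda$ be a maximal integral overring of $R$. It is finite by Theorem \ref{MainB}, and it is a graded maximal order by Theorem \ref{MainC}(a). \qed

\end{document}
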